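\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathbb{K}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cD{\mathcal{D}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fz{\mathfrak{z}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fu{\mathfrak{u}}
\DeclareMathOperator{\GL}{GL}
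\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Spectral type of i.i.d.\ block Jacobi operators]{The spectral type of i.i.d.\ block Jacobi operators without algebraic assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47B80; Secondary 37H15, 47B36, 60B15, 82B44}
\keywords{Anderson localization, block Jacobi operators, random matrix products, zero Lyapunov exponents}

\begin{abstract}
We determine the spectral type of block Jacobi operators on $\ell^2(\Z,\C^d)$ with i.i.d.\ coefficients and invertible hopping, assuming only a fractional moment. The distribution may be singular, and Lyapunov exponents may vanish on whole intervals of energies. Almost surely, there is no singular continuous spectrum and all eigenfunctions decay exponentially. The absolutely continuous spectrum is a finite union of intervals; up to finitely many points, it is the intersection of the spectra of the periodic configurations. For Schr\"odinger operators on a strip we deduce a necessary and sufficient condition for Anderson localization. The proof has parallels with the method of idempotents and compactness used by Aoun and Sert for critical random walks on projective spaces.
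\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 1$ and let $\mu$ be a probability measure on the set of Hermitian matrices
$$h=\begin{pmatrix}A&L\\ L^*&B\end{pmatrix}\in\Mat_{2d}(\C)\qquad\text{with } L\in\GL_d(\C).$$
Denote by $S$ its support in this set, and let $\omega=(h_n)_{n\in\Z}\in S^\Z$ be an i.i.d.\ sequence with law $\mu$. Letting $h_n$ act on the pair of sites $\{n,n+1\}$ and summing over $n$, one obtains the \emph{block Jacobi operator}
\begin{equation}\label{eq.H}
(H_\omega\psi)_n=L_n\psi_{n+1}+(A_n+B_{n-1})\psi_n+L_{n-1}^*\psi_{n-1}
\end{equation}
on $\ell^2(\Z,\C^d)$. The case $B=0$ is the usual quasi-one-dimensional random operator, and if moreover $L=1$ it is the Schr\"odinger operator on a strip. This paper determines the almost sure spectral type of $H_\omega$ for every $\mu$ with a fractional moment.

The problem goes back to the first rigorous works on Anderson localization. For scalar operators, pure point spectrum was established by Goldsheid--Molchanov--Pastur \cite{GMP} and Kunz--Souillard \cite{KuS} for regular distributions, and by Carmona--Klein--Martinelli \cite{CKM} for singular ones. For the Anderson model on a strip, regular distributions were treated by Goldsheid and by Lacroix \cite{La} (see also Simon \cite{Si}), and singular ones by Klein--Lacroix--Speis \cite{KLS}, on the basis of the Goldsheid--Margulis theorem \cite{GM}. The most general result we know of is due to Macera--Sodin \cite{MS}. They prove localization for real coefficients with $B=0$ and $L$ independent of $A$, under three algebraic hypotheses: the support of $A$ is irreducible, two of its elements differ by a matrix of rank one, and the support of $L$ satisfies a condition on Zariski closures. By a theorem of Goldsheid \cite{Go}, these hypotheses make the transfer matrices Zariski-dense in the symplectic group, so that no Lyapunov exponent vanishes. Other models, each requiring its own computation of a group, are surveyed in \cite{Bou}.

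Much less is known in the \emph{critical case}, by which we mean that some Lyapunov exponents vanish. Kotani--Simon theory \cite{KS} relates vanishing exponents to absolutely continuous spectrum, but it ignores sets of energies of Lebesgue measure zero, and these carry the singular spectrum. The closest work is that of Sadel--Schulz-Baldes \cite{SSB}, on a class of random Dirac operators with two vanishing exponents. They exclude singular spectrum when the distribution is absolutely continuous and leave singular distributions open. Note that vanishing exponents need not come from a deterministic direct summand: they can be forced by an index (Remark \ref{rk.walk}).

Here we remove all algebraic hypotheses, and in particular we treat the critical case. We show that the singular spectrum is always exponentially localized (Theorem \ref{thm.main}), we compute the absolutely continuous spectrum with its multiplicity (Theorem \ref{thm.ac}), and we characterize localization for Schr\"odinger operators (Theorem \ref{thm.strip}).

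\bigskip

Put $|h|=\|h\|+\|L^{-1}\|$. We say that $\mu$ has a \emph{fractional moment} if $\int|h|^\eta\,d\mu(h)<\infty$ for some $\eta>0$. This is assumed throughout the paper.

\begin{theorem}[Singular spectrum]\label{thm.main}
Almost surely, $H_\omega$ has no singular continuous spectrum and each of its eigenfunctions decays exponentially.
\end{theorem}

Eigenvalues may be embedded in the absolutely continuous spectrum, as one sees by taking a direct sum. The absolutely continuous spectrum itself is determined by the periodic sequences in $S^\Z$.

\begin{theorem}[Absolutely continuous spectrum]\label{thm.ac}
There are a finite set $\cE\subset\R$ and a locally constant function $r:\R\setminus\cE\to\{0,\dots,2d\}$, both depending only on $S$, with the following properties.
\begin{enumerate}
\item Almost surely, the absolutely continuous part of $H_\omega$ has multiplicity $r(E)$ at Lebesgue-almost every $E$.
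\item For every periodic $\omega'\in S^\Z$, the absolutely continuous part of $H_{\omega'}$ has multiplicity at least $r$ almost everywhere. For each $E_0\notin\cE$, some periodic $\omega'$ gives equality almost everywhere near $E_0$.
\item Almost surely, $\sigma_{ac}(H_\omega)$ is a finite union of intervals and
$$\sigma_{ac}(H_\omega)\ \subset\bigcap_{\omega'\in S^\Z\ \mathrm{periodic}}\sigma(H_{\omega'})\ \subset\ \sigma_{ac}(H_\omega)\cup\cE.$$
\end{enumerate}
\end{theorem}

The function $r$ is given by the algebraic formula \eqref{eq.r}. For scalar operators, the first inclusion in (3) is an instance of the semicontinuity theorem of Last--Simon \cite{LS}. Together, the two theorems give the following criterion.

\begin{corollary}
The operator $H_\omega$ almost surely has a basis of exponentially decaying eigenfunctions if and only if the spectra of the periodic operators $H_{\omega'}$, $\omega'\in S^\Z$, have only finitely many points in common.
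\end{corollary}

For Schr\"odinger operators the criterion becomes elementary: the only obstruction to localization is a free channel.

\begin{theorem}[Schr\"odinger operators on a strip]\label{thm.strip}
Let $(H_\omega\psi)_n=\psi_{n+1}+V_n\psi_n+\psi_{n-1}$, where the $V_n$ are i.i.d.\ Hermitian $d\times d$ matrices and $\E\|V_0\|^\eta<\infty$ for some $\eta>0$. The following are equivalent.
\begin{itemize}
\item[(i)] There are no $x\in\C^d\setminus\{0\}$ and $v\in\R$ such that $V_0x=vx$ almost surely.
\item[(ii)] Almost surely, $H_\omega$ has a basis of exponentially decaying eigenfunctions.
\item[(iii)] Outside a finite set of real energies, no Lyapunov exponent of the transfer matrices vanishes.
\end{itemize}
\end{theorem}

For example, if $V_n$ takes two values $V$ and $V'$, localization holds exactly when $\ker(V-V')$ contains no eigenvector of $V$. The hypotheses of \cite{Go,MS} require here that $V-V'$ have rank one. Under their hypotheses, Macera and Sodin also obtain a sharp rate of decay and dynamical localization. We do not address these two questions.

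\subsection{Outline of the proof}

The strategy has parallels with the work of Aoun--Sert \cite{AS} on critical random walks on projective spaces. They extract an idempotent from long products of matrices, observe that it respects every invariant subspace, and show that compressing the semigroup by it leaves a group which is compact modulo scalars. This excludes unipotent behaviour in the critical directions and yields complete reducibility. Their theorem concerns a single random walk, whereas the energies carrying the singular spectrum depend on $\omega$.

We regard the transfer matrices as generating one algebraic group $\mathbf G$ over the field $\C(z)$, where $z$ is the energy. Our idempotent $\Pi(z)$ is a limit of projections onto the unstable spaces of long products, and it is an affine function of the Green matrix. This has two consequences (Theorem \ref{thm.key}). Positivity of the spectral measure forces $\mathbf G$ to be reductive, and the behaviour as $z\to\infty$ places $2\Pi-1$ in the Lie algebra of $\mathbf G$. At a typical point of the singular spectrum, $\Pi(z)$ blows up, and its normalized limit is a \emph{nilpotent} element of this Lie algebra with a polynomially bounded adjoint orbit (Proposition \ref{prop.density}).

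We then leave $\C^{2d}$ and work in the adjoint representation. Zero exponents are still present, but the corresponding directions form the Lie algebra of a compact group times a split torus, which contains no nilpotent element. Compressing by a second idempotent turns this into a hyperbolicity estimate on the nilpotent cone (Lemma \ref{lemma.compress}). An elimination of double resonances, modelled on \cite{BDF,JZ,GK,MS}, then gives exponential decay at all energies simultaneously.

Theorem \ref{thm.key} and formula \eqref{eq.r} have analogues in Hodge theory, namely Deligne's semisimplicity theorem \cite{De} and Filip's count of zero exponents \cite{Fi}. No Hodge theory is used below.

\section{Preliminary reduction}\label{sec.prelim}

In this section we set up the spectral theory of $H_\omega$ and reduce Theorem \ref{thm.main} to the following statement. The measure $\rho$ and the matrices $M_n(E)$ are defined below, and $\rho_s$ is the singular part of $\rho$.

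\begin{theorem}\label{thm.inter}
There is a finite set $\cE\subset\R$ such that, almost surely, for $\rho_s$-almost every $E\notin\cE$, the sequence $M_n(E)$ decays exponentially as $|n|\to\infty$.
\end{theorem}

Call $\omega\in S^\Z$ \emph{admissible} if $|h_n|$ grows at most polynomially and has a finite lower limit at both $+\infty$ and $-\infty$. Periodic sequences are admissible, and so is almost every sequence, by the Borel--Cantelli lemmas. For admissible $\omega$, the operator $H=H_\omega$ is essentially self-adjoint on finitely supported sequences. Indeed, if $\psi\in\ell^2$ solves $H\psi=\pm i\psi$, summation by parts gives
$$\sum_{a<n\leq b}\|\psi_n\|^2\leq\|L_a\|\,\|\psi_a\|\,\|\psi_{a+1}\|+\|L_b\|\,\|\psi_b\|\,\|\psi_{b+1}\|,$$
so $\psi=0$.

Put $R_n\psi=(\psi_n,\ L_{n-1}^*\psi_{n-1}+B_{n-1}\psi_n)\in\C^{2d}$. The equation $H\psi=z\psi$ is equivalent to the recursion $R_{n+1}\psi=T_{h_n}(z)R_n\psi$, where
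$$T_h(z)=\begin{pmatrix}1&0\\B&1\end{pmatrix}\begin{pmatrix}L^{-1}&0\\0&L^*\end{pmatrix}\begin{pmatrix}z-A&-1\\1&0\end{pmatrix}\in\GL_{2d}(\C[z]).$$
Thus $R_0$ identifies the space of solutions with $\C^{2d}$, and $R_n\psi=\Phi_n(z)R_0\psi$, where $\Phi_0=1$ and $\Phi_{n+1}=T_{h_n}\Phi_n$ for $n\in\Z$. Checking each factor, one finds
\begin{equation}\label{eq.J}
T_h(\bar z)^*JT_h(z)=J,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
The group $\{g:g^*Jg=J\}$ has Lie algebra $\fu=\{MJ:M=M^*\}$, on which it acts by
\begin{equation}\label{eq.Ad}
\Ad(g)(MJ)=(gMg^*)J.
\end{equation}

For admissible $\omega$, consider the matrix-valued measure $\mathsf M(\cdot)=R_01_{(\cdot)}(H)R_0^*$ and its trace $\rho$. The density $M=d\mathsf M/d\rho$ is non-negative and has trace one. We set
$$M_n(E)=\Phi_n(E)M(E)\Phi_n(E)^*,\qquad \cG(z)=R_0(H-z)^{-1}R_0^*=\int\frac{d\mathsf M(E)}{E-z}.$$
The next lemma is standard; its second part is Shnol's lemma.

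\begin{lemma}\label{lemma.shnol}
Let $\omega$ be admissible.
\begin{enumerate}
\item The range of $R_0^*$ is cyclic for $H$, and $R_n1_F(H)R_n^*=\int_FM_n\,d\rho$ for every Borel set $F\subset\R$.
\item For $\rho$-almost every $E$, the sequence $M_n(E)$ is polynomially bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
The recursion above holds for an arbitrary sequence $\psi$ if $z\psi$ is replaced by $H\psi$. Hence, writing $\Phi_n(z)=\sum_j\Phi_{n,j}z^j$, we have $R_n=\sum_j\Phi_{n,j}R_0H^j$. This gives (1), because the ranges of the $R_n^*$ span the finitely supported sequences. Next, $\int\tr M_n\,d\rho=\tr R_nR_n^*$ is polynomially bounded. So $\sum_n(1+|n|)^{-q}\tr M_n$ is $\rho$-integrable for large $q$, which gives (2).
\end{proof}

By cyclicity, $H$ is unitarily equivalent to multiplication by $E$ on $L^2(\mathsf M)$. In particular $\rho$ is a maximal spectral measure. The multiplicity of the absolutely continuous part is $\rk W(E)$, where $W$ is the density of the absolutely continuous part of $\mathsf M$ with respect to Lebesgue measure.

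\begin{proof}[Proof of Theorem \ref{thm.main} (using Theorem \ref{thm.inter})]
Suppose that $M_n(E)$ decays exponentially. A non-zero vector in the range of $M(E)$ is then the initial value of an exponentially decaying solution, so $E$ is an eigenvalue. Hence $\rho_s$ is carried by the eigenvalues together with $\cE$. This set is countable, so $\rho_s$ is purely atomic.

An eigenvalue $E\notin\cE$ is an atom of $\rho_s$, so Theorem \ref{thm.inter} applies to it. By Lemma \ref{lemma.shnol}, any corresponding unit eigenfunction satisfies $\|R_n\psi\|^2\leq\rho(\{E\})\tr M_n(E)$, and therefore decays exponentially.

Finally, a fixed $E\in\cE$ is almost surely not an eigenvalue. Indeed, the traces of the diagonal blocks of $1_{\{E\}}(H_\omega)$ form a non-negative stationary sequence with sum at most $2d$, so they vanish almost surely.
\end{proof}

\section{The algebraic group generated by the transfer matrices}\label{sec.group}

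Let $\K=\C(z)$, and let $\Gamma\subset\GL_{2d}(\C[z])$ be the semigroup generated by the $T_h$, $h\in S$. Its Zariski closure $\mathbf G$ is an algebraic group over $\K$, with Lie algebra $\fg\subset\Mat_{2d}(\K)$. The general facts on algebraic groups that we use can be found in \cite{Bo}.

If $U$ is a subspace of $\K^N$, then $U\cap\C[z]^N$ is a direct summand of $\C[z]^N$, because the quotient is torsion-free. For $z\in\C$, we denote by $U(z)\subset\C^N$ the set of values at $z$ of the elements of this module. It has dimension $\dim_\K U$, and it is cut out by the values at $z$ of the polynomial linear forms vanishing on $U$.

For admissible $\omega$ and $z\notin\R$, put
$$\Pi(z)=Q-\cG(z)J,\qquad Q=\begin{pmatrix}1&0\\B_{-1}&0\end{pmatrix}.$$
The main result of this section is the following.

\begin{theorem}\label{thm.key}
The group $\mathbf G$ is reductive. Moreover, for every admissible $\omega$ and every $z\notin\R$,
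$$\Pi(z)^2=\Pi(z)\qquad\text{and}\qquad 2\Pi(z)-1\in\fg(z).$$
\end{theorem}

\subsection{The idempotent of a periodic sequence}

\begin{lemma}\label{lemma.periodic}
Let $\omega$ have period $n$, let $\gamma=\Phi_n\in\Gamma$, and let $z\notin\R$.
\begin{enumerate}
\item No eigenvalue $\zeta$ of $\gamma(z)$ has modulus one. As $z\to\infty$, they all satisfy $\big|\log|\zeta|\big|=n\log|z|+O(1)$.
\item $\Pi(z)$ is the spectral projection of $\gamma(z)$ associated with $\{|\zeta|>1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\zeta=w^n$. An eigenvector gives a solution $\psi_m=w^m\varphi_m$, where $\varphi\neq0$ is $n$-periodic. The equation becomes
$$z\varphi=(w\mathbf L+\mathbf V+w^{-1}\mathbf L^*)\varphi$$
on $\C^{nd}$, where $\mathbf V$ is Hermitian and $(\mathbf L\varphi)_m=L_m\varphi_{m+1}$. If $|w|=1$, the operator on the right is Hermitian, and $z$ is real. Since $\mathbf L$ is invertible, $t=\max(|w|,|w|^{-1})$ satisfies $ct-C\leq|z|\leq Ct$ for constants $c,C>0$ depending on $\omega$. This gives the asymptotics.

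(2) Let $\psi$ be a solution and $u=R_0\psi$. Let $\chi_+$ and $\chi_-$ be the indicator functions of $\{m\geq0\}$ and $\{m<0\}$. Since $R_0^*(a,b)=\delta_0(a+B_{-1}b)+\delta_{-1}L_{-1}b$, formula \eqref{eq.H} gives
$$(H-z)\chi_\pm\psi=\pm R_0^*Ju,\qquad R_0\chi_+\psi=Qu,\qquad R_0\chi_-\psi=(1-Q)u.$$
If $u$ is in the stable space of $\gamma(z)$, then $\chi_+\psi\in\ell^2$, so $\cG(z)Ju=Qu$ and $\Pi(z)u=0$. If $u$ is in the unstable space, then $\chi_-\psi\in\ell^2$, so $\cG(z)Ju=(Q-1)u$ and $\Pi(z)u=u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.key}}
There are three steps.

\smallskip
(i) \emph{Complete reducibility.} By \eqref{eq.J}, $\Gamma$ preserves the non-degenerate sesquilinear form $(u,u')\mapsto u(\bar z)^*Ju'(z)$ on $\K^{2d}$. Let $U\subset\K^{2d}$ be an invariant subspace. Its orthogonal $U^\perp$ is invariant and has complementary dimension. We show that $U'=U\cap U^\perp$ is zero.

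Let $u\in U'$ be polynomial, and write $v=Ju=\sum_jv_jz^j$. Fix a constant sequence $\omega\in S^\Z$, so that $H$ is bounded. By Lemma \ref{lemma.periodic}, $\Pi(z)$ is a polynomial in $T_{h_0}(z)$, so it preserves $U'(z)$. As $U'$ is isotropic, $u(\bar z)^*J\Pi(z)u(z)=0$. This means that
$$v(\bar z)^*\cG(z)v(z)=v(\bar z)^*Qu(z),$$
and the right side is a polynomial. The left side differs by a polynomial from the Stieltjes transform of the compactly supported measure $v(E)^*d\mathsf M(E)v(E)$. This transform is thus a polynomial tending to zero at infinity, so the measure vanishes.

The total mass of this measure is $\|f\|^2$, where $f=\sum_jH^jR_0^*v_j$. So $f=0$. Each term of $f$ is finitely supported, so we may pair it with an arbitrary solution $\psi$ at a real energy $E$. We get $v(E)^*R_0\psi=0$. Since $E$ and $R_0\psi$ are arbitrary, $v=0$.

Hence $\Gamma$ acts completely reducibly on $\K^{2d}$. The unipotent radical of $\mathbf G$ is defined over $\K$ and acts trivially on each irreducible summand, so it is trivial.

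\smallskip
(ii) \emph{Periodic sequences.} Let $\omega$, $n$ and $\gamma$ be as in Lemma \ref{lemma.periodic}. On a half-plane $\{\operatorname{Im}z>t_0\}$ with $t_0$ large, the distinct eigenvalues $\zeta_1,\dots,\zeta_s$ of $\gamma(z)$ and their spectral projections $P_1,\dots,P_s$ are holomorphic. Let $\K'\supset\K$ be the field of meromorphic functions on this half-plane.

The semisimple part $\sum\zeta_jP_j$ of $\gamma$ belongs to $\mathbf G(\K')$. A closed subgroup of a split torus is an intersection of kernels of characters. Hence, over $\K'$, the group $\mathbf G$ contains
$$\Big\{\sum_jt_jP_j\ :\ \prod_jt_j^{m_j}=1\ \text{ for every $m\in\Z^s$ such that }\prod_j\zeta_j^{m_j}\equiv1\Big\}.$$
By Lemma \ref{lemma.periodic}, $\log|\zeta_j(it)|=\varepsilon_jn\log t+O(1)$ as $t\to+\infty$, where $\varepsilon_j=\pm1$ is the constant sign of $\log|\zeta_j|$. So every relation $\prod\zeta_j^{m_j}\equiv1$ forces $\sum m_j\varepsilon_j=0$. The one-parameter group $t\mapsto\sum t^{\varepsilon_j}P_j$ therefore lies in $\mathbf G$, and its derivative $\sum\varepsilon_jP_j=2\Pi-1$ lies in $\fg\otimes_\K\K'$.

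Thus every polynomial linear form vanishing on $\fg$ vanishes on $2\Pi(z)-1$ in the half-plane. Since $H$ is bounded, $\C\setminus\sigma(H)$ is connected. By analytic continuation, $2\Pi(z)-1\in\fg(z)$ for all $z\notin\R$. The identity $\Pi^2=\Pi$ is part of Lemma \ref{lemma.periodic}.

\smallskip
(iii) \emph{Admissible sequences.} Let $\omega^{(n)}\in S^\Z$ be periodic and agree with $\omega$ on $[-n,n]$. The operators $H_{\omega^{(n)}}$ converge to $H_\omega$ on finitely supported sequences, which form a common core. So they converge in the strong resolvent sense, and the matrices $\Pi(z)$ converge. Both assertions pass to the limit. \qed

\subsection{Consequences at real energies}\label{subsec.real}

By Theorem \ref{thm.key}, $\fg=\fz\oplus\fh$, where the centre $\fz$ is the Lie algebra of a torus and $\fh=[\fg,\fg]$ is semisimple. Put $D=\dim_\K\fh$.

By \eqref{eq.J}, the map $g\mapsto J^{-1}(g(\bar z)^*)^{-1}J$ fixes $\Gamma$ pointwise, so it preserves $\mathbf G$. Hence the semilinear involution $X\mapsto-J^{-1}X(\bar z)^*J$ preserves $\fg$, $\fz$ and $\fh$. The polynomial elements of each of these algebras therefore have a $\C[z]$-basis fixed by the involution. For real $E$, the values at $E$ of these bases are bases over $\R$ of
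$$\fg_E=\fg(E)\cap\fu,\qquad\fz_E=\fz(E)\cap\fu,\qquad\fh_E=\fh(E)\cap\fu.$$
These real Lie algebras are normalized by $\Gamma(E)=\{\gamma(E):\gamma\in\Gamma\}$, and $\fz_E$ is central in $\fg_E$.

Let $\nu(X)$ be the number of eigenvalues of $X\in\Mat_{2d}(\C)$ lying in $i\R$, counted with algebraic multiplicity. We define
\begin{equation}\label{eq.r}
r(E)=\min\{\nu(X):X\in\fg_E\}.
\end{equation}

\begin{proposition}\label{prop.finite}
There is a finite set $\cE\subset\R$, depending only on $S$, such that $r$ is locally constant on $\R\setminus\cE$ and the following hold for $E\in\R\setminus\cE$.
\begin{enumerate}
\item $\fg_E=\fz_E\oplus\fh_E$, the algebra $\fh_E$ is semisimple, and every nilpotent matrix in $\fg_E$ belongs to $\fh_E$.
\item The Zariski closure of $\Ad\Gamma(E)$ in $\Aut(\fh_E)$ contains the identity component.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\fg_E$ has a basis which is polynomial in $E$, the Tarski--Seidenberg theorem shows that $r$ is semialgebraic. Being integer-valued, it has finitely many discontinuities.

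(1) The Killing form of $\fh$ is non-degenerate. So is the trace form on $\fz$, since over an algebraic closure $\fz$ is conjugate to a span of integer diagonal matrices. Moreover $\tr(ZY)=0$ for $Z\in\fz$ and $Y\in\fh$. These facts and the direct sum decomposition specialize to all but finitely many $E$. For such $E$, let $X=Z+Y\in\fz_E\oplus\fh_E$ be nilpotent. For $Z'\in\fz_E$ the matrix $XZ'$ is nilpotent, so $\tr(ZZ')=\tr(XZ')=0$. Hence $Z=0$.

(2) By Jordan's theorem, there is $m\geq1$ such that the $m$-th powers commute in every finite linear group of degree at most $D$ over $\R$. A linear form on $\operatorname{End}(\fh)$ vanishing on all $\Ad\gamma^m$, $\gamma\in\Gamma$, vanishes on all $\Ad g^m$, $g\in\mathbf G$. Differentiating at the identity, we see that it vanishes on $\ad\fh$. So the images under $\ad$ of our basis of $\fh$ are $\K$-linear combinations of finitely many $\Ad\gamma^m$. We add the real poles of the coefficients to $\cE$. Then, for $E\notin\cE$,
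\begin{equation}\label{eq.span}
\ad\fh_E\subset\operatorname{span}\{\Ad\gamma(E)^m:\gamma\in\Gamma\}.
\end{equation}

The Zariski closure in (2) has Lie algebra $\ad\fh'$, for some $\Gamma(E)$-invariant subspace $\fh'\subset\fh_E$. By \eqref{eq.span}, $\fh'$ is an ideal. The complementary ideal $\fh''$ is invariant and commutes with $\fh'$, so $\Gamma(E)$ acts on $\fh''$ through a finite group. By \eqref{eq.span} and the choice of $m$, the operators $\ad Y$, $Y\in\fh''$, commute. Since $\fh''$ is semisimple, it is zero.
\end{proof}

From now on, $\cE$ denotes this set.

\subsection{Consequences for the spectral measure}

We need Poltoratskii's theorem \cite{Po,JL}. Denote by $F_\sigma$ the Stieltjes transform of a measure $\sigma$. If $\rho$ is a finite positive measure on $\R$ and $f\in L^1(\rho)$, then for $\rho_s$-almost every $E$, as $t\downarrow0$,
$$|F_\rho(E+it)|\to\infty\qquad\text{and}\qquad F_{f\rho}(E+it)/F_\rho(E+it)\to f(E).$$

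\begin{proposition}\label{prop.density}
Let $\omega$ be admissible.
\begin{enumerate}
\item $M(E)J\in\fg_E$ for $\rho$-almost every $E$.
\item $(M(E)J)^2=0$ for $\rho_s$-almost every $E$.
\item $\rk W(E)\geq r(E)$ for Lebesgue-almost every $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Poltoratskii's theorem, for $\rho_s$-almost every $E$,
$$M(E)J=-\lim_{t\downarrow0}\frac{\Pi(E+it)}{F_\rho(E+it)},$$
and the denominator tends to infinity. Theorem \ref{thm.key} shows that this limit has square zero and lies in $\fg(E)$. This proves (2), and (1) for $\rho_s$.

For Lebesgue-almost every $E$, the boundary values $\cG(E\pm i0)$ exist and equal $G_0\pm i\pi W(E)$, with $G_0$ Hermitian. Thus
$$2\Pi(E\pm i0)-1=X\mp iN,\qquad X=2Q-1-2G_0J,\quad N=2\pi W(E)J.$$
The matrix $(2Q-1)J^{-1}$ is Hermitian, so $X,N\in\fu$. Both matrices $X\mp iN$ lie in $\fg(E)$, so $X,N\in\fg_E$. Since $M=W/\tr W$ almost everywhere for the absolutely continuous part of $\rho$, this completes (1).

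Finally, $(X\mp iN)^2=1$ gives $XN+NX=0$ and $X^2-N^2=1$. So $X$ preserves $\ker N$ and satisfies $X^2=1$ there. Hence $r(E)\leq\nu(X)\leq\rk N$, which is (3).
\end{proof}

\section{Nilpotent orbits of the adjoint random walk}\label{sec.nil}

This section contains the probabilistic part of the argument. By the \emph{orbit} of $X\in\fg_E$ we mean the sequence $X_n=\Ad(\Phi_n(E))X$, $n\in\Z$.

\begin{theorem}\label{thm.nil}
Every $E_0\in\R\setminus\cE$ has a neighbourhood $I\subset\R\setminus\cE$ such that the following holds almost surely. For every $E\in I$, every polynomially bounded orbit of a nilpotent matrix $X\in\fh_E$ decays exponentially as $|n|\to\infty$.
\end{theorem}

Fix $E_0\notin\cE$ and put $\fs=\fh_{E_0}$ and $G=\Aut(\fs)$. The basis of $\fh$ chosen in \S\ref{subsec.real} identifies each $\fh_E$ with $\R^D$. Let $\Theta_h(z)$ be the matrix of $\Ad T_h(z)$ in this basis. The coordinates in the basis are given by fixed polynomial linear forms. Hence $\Theta_h$ is a real polynomial matrix whose degree is bounded independently of $h$, and $\|\Theta_h(z)^{\pm1}\|\leq C|h|^6$ for $z$ in any fixed compact set.

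Semisimple Lie algebras are rigid: a Lie bracket close to a semisimple one is isomorphic to it through a linear map close to the identity \cite{NR,CSS}. So for real $E$ near $E_0$ there are Lie algebra isomorphisms $\phi_E:\fh_E\to\fs$, with $\phi_E\to\phi_{E_0}=1$ as $E\to E_0$. We put
$$g_h(E)=\phi_E\Theta_h(E)\phi_E^{-1}\in G.$$

We use the usual structure theory of $\fs$ (see \cite{Kn}). Fix a Cartan involution, the associated inner product, a Cartan subspace $\fa$ and a system of positive restricted roots. They give an orthogonal decomposition
$$\fs=\fn^-\oplus(\fm\oplus\fa)\oplus\fn,$$
with projections $\pi_-,\pi_0,\pi_+$. Here $\fm\oplus\fa$ is the centralizer of $\fa$, the operators in $\ad\fm$ are skew-symmetric, and those in $\ad\fa$ are symmetric. Put $k=\dim\fn$. If $k=0$, then $\fs$ is compact and has no non-zero $\ad$-nilpotent element, so Theorem \ref{thm.nil} is trivial. In the rest of this section we assume $k\geq1$.

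Every $g\in G$ can be written $g=\kappa e^{\ad a}\kappa'$, where $\kappa,\kappa'\in G$ are orthogonal and $a$ lies in the closed positive chamber. The singular values $s_1(g)\geq\dots\geq s_D(g)$ therefore satisfy
\begin{equation}\label{eq.sk}
s_k(g)=\min_{\alpha>0}e^{\alpha(a)},\qquad s_{k+1}(g)=1.
\end{equation}

\subsection{Compression by an idempotent}

The next lemma says that a nilpotent element can remain small in both time directions only if there is cancellation in $\wedge^k$.

\begin{lemma}\label{lemma.compress}
There is $C>0$ such that for all $g_1,g_2\in G$ and every $\ad$-nilpotent $X\in\fs$ of norm one,
$$\frac{\|\wedge^k(g_2g_1)\|}{\|\wedge^kg_2\|\,\|\wedge^kg_1\|}\leq C\tau^{1/D},\qquad\text{where}\quad\tau=\frac{\max(1,\|g_2X\|,\|g_1^{-1}X\|)}{\min(s_k(g_1),s_k(g_2))}.$$
\end{lemma}

\begin{proof}
We may assume $\tau\leq1$. Write $g_1=\kappa_1e^{\ad a_1}\kappa_1'$ and $g_2=\kappa_2'e^{\ad a_2}\kappa_2$. Put $\kappa=\kappa_2\kappa_1$ and $Z=\kappa_1^{-1}X$. By \eqref{eq.sk},
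$$\|\pi_-Z\|\leq\frac{\|g_1^{-1}X\|}{s_k(g_1)}\leq\tau,\qquad\|\pi_+\kappa Z\|\leq\frac{\|g_2X\|}{s_k(g_2)}\leq\tau.$$
\begin{enumerate}[label=(\roman*)]
\item Let $Z'=Z-\pi_-Z$. Since $(\ad Z)^D=0$, we have $\|(\ad Z')^D\|\leq C\tau$. So $\ad Z'$ has spectral radius at most $C\tau^{1/D}$. With respect to the root spaces, $\ad Z'$ is block triangular with diagonal part $\ad\pi_0Z$. The latter operator is normal, being the sum of a symmetric and a skew-symmetric operator which commute. Its norm thus equals its spectral radius. As $\ad$ is injective, $\|\pi_0Z\|\leq C\tau^{1/D}$, and so
$$\|Z-\pi_+Z\|\leq C\tau^{1/D}.$$

\item Let $\delta$ be the absolute value of the determinant of $\pi_+\kappa\pi_+$ on $\fn$. This map is a contraction, so $\delta\leq1$ and $\delta$ is at most its smallest singular value. Hence
$$\delta\leq\|\pi_+\kappa\pi_+Z\|+\|Z-\pi_+Z\|\leq\tau+2\|Z-\pi_+Z\|\leq C\tau^{1/D}.$$

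\item By \eqref{eq.sk}, the operator $\wedge^ke^{\ad a_i}$, divided by its norm, is within $1/s_k(g_i)\leq\tau$ of the rank one idempotent $\wedge^k\pi_+$. The ratio in the statement is therefore at most $\|\wedge^k(\pi_+\kappa\pi_+)\|+2\tau=\delta+2\tau$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Lyapunov exponents and large deviations}

We recall three classical facts (see also \cite{BL,BQ}). Consider a probability measure with finite first logarithmic moment on the linear group of a real vector space $\cY$ of dimension at least two. Suppose that the Zariski closure of the semigroup generated by its support is strongly irreducible and contains a proximal element, that is, one with a unique and simple eigenvalue of maximal modulus. Then:
\begin{itemize}
\item[(a)] the semigroup itself contains a proximal element \cite{GM};
\item[(b)] the top Lyapunov exponent is simple \cite{GR};
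\item[(c)] $\frac1m\E\log\|g_m\cdots g_1y\|$ converges to the top exponent, uniformly over unit vectors $y\in\cY$ \cite[Part A, Chapter III]{BL}.
\end{itemize}

Let $\lambda_1\geq\dots\geq\lambda_D$ be the Lyapunov exponents of the matrices $\Theta_{h_n}(E_0)$, and put $\Lambda_j=\lambda_1+\dots+\lambda_j$, with $\Lambda_0=0$. Let $\cY\subset\wedge^k\fs$ be the span of the $G$-orbit of the line $\wedge^k\fn$. The next lemma is the classical regularity of the Lyapunov vector. We include the proof because $G$ may be disconnected.

\begin{lemma}\label{lemma.gap}
The walk $\wedge^kg_{h_n}(E_0)$ on $\cY$ satisfies the above hypotheses, and its top exponent is $\Lambda_k$. We have $\lambda_k>0=\lambda_{k+1}$. Moreover, there is $\gamma\in\Gamma$ such that, for all real $E$ near $E_0$, exactly $k$ eigenvalues of $\Ad\gamma(E)$ on $\fh_E$ have modulus greater than one.
\end{lemma}

\begin{proof}
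Minimal parabolic subalgebras are conjugate under the identity component $G^\circ$, so $\cY$ is spanned by the $G^\circ$-orbit of $\wedge^k\fn$. For $a$ in the open chamber, $\wedge^k\fn$ is the top eigenspace of $\wedge^ke^{\ad a}$. Being a line, it lies in one summand of a decomposition of $\wedge^k\fs$ into $G^\circ$-irreducible subspaces. So $\cY$ is $G^\circ$-irreducible, and $e^{\ad a}$ is proximal on it. The hypotheses now follow from Proposition \ref{prop.finite}(2).

Let $\chi$ be the weight of $\wedge^k\fn$. For $\alpha>0$, a non-zero root vector of $-\alpha$ does not normalize $\fn$, so $\chi-\alpha$ is a weight of $\cY$. With \eqref{eq.sk}, this shows that the two largest singular values of $g\in G$ on $\cY$ are $\|\wedge^kg\|$ and $\|\wedge^kg\|/s_k(g)$. Hence the top exponent on $\cY$ is $\Lambda_k$, and (b) gives $\lambda_k>0$. Also $\lambda_{k+1}=0$ by \eqref{eq.sk}.

By (a), there is $\gamma\in\Gamma$ such that $s_k(\Ad\gamma(E_0)^n)$ grows exponentially. Then $\Ad\gamma(E)$ has at least $k$ eigenvalues outside the unit circle for $E=E_0$, and hence for $E$ near $E_0$. It is conjugate to an element of $G$, so by \eqref{eq.sk} it has at most $k$.
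\end{proof}

For an interval of integers $\Delta=[a,b)$ and $0\leq j\leq k$, we put
$$p_{\Delta,j}(z)=\big\|\wedge^j\big(\Theta_{h_{b-1}}(z)\cdots\Theta_{h_a}(z)\big)\big\|_{HS},\qquad p_\Delta=p_{\Delta,k},$$
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The use of subharmonicity in the next proof goes back to Craig--Simon \cite{CS}.

\begin{lemma}\label{lemma.ld}
For every $\epsilon>0$ there are $\delta,c,C>0$ such that the following hold for every interval $\Delta$ of length $n$.
\begin{enumerate}
\item With probability at least $1-Ce^{-cn}$, we have $p_{\Delta,j}(z)\leq e^{(\Lambda_j+\epsilon)n}$ for all $j\leq k$ and all complex $z$ with $|z-E_0|\leq2\delta$.
\item For every real $E$ with $|E-E_0|\leq\delta$, we have $\PP\big(p_\Delta(E)\leq e^{(\Lambda_k-\epsilon)n}\big)\leq Ce^{-cn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $m$ such that $\E\log p_{[0,m),j}(E_0)<(\Lambda_j+\epsilon/2)m$ for all $j$. By the moment assumption, for some small $t>0$,
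$$\E\,p_{[0,m),j}(z)^t<e^{t(\Lambda_j+\epsilon/2)m}$$
at $z=E_0$. By dominated convergence this persists on a disc $|z-E_0|\leq3\delta$. Submultiplicativity and independence give $\E\,p_{\Delta,j}(z)^t\leq Ce^{t(\Lambda_j+\epsilon/2)n}$ on this disc. The function $p_{\Delta,j}^t$ is subharmonic, so its supremum on the disc of radius $2\delta$ is at most a constant times its integral over the disc of radius $3\delta$. Markov's inequality gives (1).

(2) Let $\widehat g_n(E)$ be the restriction of $\wedge^k(g_{h_{n-1}}(E)\cdots g_{h_0}(E))$ to the $G$-invariant space $\cY$. By (c), the moment assumption and the inequality $e^{-x}\leq1-x+x^2e^{|x|}$, there are $m$ and a small $t>0$ such that
$$\sup_{y\in\cY,\ \|y\|=1}\E\,\|\widehat g_m(E)y\|^{-t}<e^{-t(\Lambda_k-\epsilon/2)m}$$
at $E=E_0$. By dominated convergence this persists for real $E$ near $E_0$. Conditioning on successive blocks of length $m$, we get $\E\|\widehat g_n(E)y\|^{-t}\leq Ce^{-t(\Lambda_k-\epsilon/2)n}$ for unit vectors $y$. Since $\|\widehat g_n(E)y\|\leq Cp_{[0,n)}(E)$, Markov's inequality gives (2), after decreasing $\delta$.
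\end{proof}

\begin{lemma}[No double resonance]\label{lemma.double}
For every $\epsilon>0$ there are a neighbourhood $I\subset\R$ of $E_0$ and $c,C>0$ such that, for disjoint intervals $\Delta,\Delta'$ of length $n$,
$$\PP\Big(\exists E\in I:\ \max\big(p_\Delta(E),p_{\Delta'}(E)\big)\leq e^{(\Lambda_k-\epsilon)n}\Big)\leq Ce^{-cn}.$$
\end{lemma}

\begin{proof}
Let $\delta_1,c_1$ be given by Lemma \ref{lemma.ld} for $\epsilon$. Apply the lemma again with $\epsilon'=\min(\epsilon/2,c_1/8)$, obtaining a radius $\delta\leq\delta_1$. Put $I=[E_0-\delta,E_0+\delta]$ and
$$\mathcal B=\{E\in I:p_\Delta(E)\leq e^{(\Lambda_k-\epsilon)n}\}.$$
On the real line, $p_\Delta^2$ is a polynomial of degree $O(n)$. So $\mathcal B$ is a union of $O(n)$ closed intervals, whose endpoints depend only on $(h_i)_{i\in\Delta}$. Outside an event of exponentially small probability, the following hold.
\begin{itemize}
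\item The set $\mathcal B$ has Lebesgue measure at most $e^{-c_1n/2}$. This follows from Lemma \ref{lemma.ld}(2), Fubini's theorem and Markov's inequality.
\item We have $p_{\Delta'}>e^{(\Lambda_k-\epsilon')n}$ at all endpoints of $\mathcal B$. This follows from independence and Lemma \ref{lemma.ld}(2).
\item The function $p_{\Delta'}$ is Lipschitz on $I$ with constant $\delta^{-1}e^{(\Lambda_k+\epsilon')n}$. This follows from Lemma \ref{lemma.ld}(1) and Cauchy's estimate.
\end{itemize}
Then, everywhere on $\mathcal B$,
$$p_{\Delta'}\geq e^{(\Lambda_k-\epsilon')n}\big(1-\delta^{-1}e^{-c_1n/4}\big),$$
which exceeds $e^{(\Lambda_k-\epsilon)n}$ for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.nil}}

Let $\epsilon=\lambda_k/(16(D+1))$. Take $I$ so small that Lemmas \ref{lemma.ld} and \ref{lemma.double} apply on $I$ and that $\|\phi_E^{\pm1}\|\leq2$ for $E\in I$. Call a site $y\in\Z$ \emph{$(\ell,E)$-good} if $p_{[y-\ell,y+\ell)}(E)>e^{2(\Lambda_k-\epsilon)\ell}$.

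For $x\in\Z$, put $\ell=\lfloor|x|/2\rfloor$. The intervals $[-\ell,\ell)$ and $[x-\ell,x+\ell)$ are disjoint. By the Borel--Cantelli lemma, almost surely, the following hold for all large $|x|$ and all $E\in I$:
\begin{itemize}
\item the bounds of Lemma \ref{lemma.ld}(1) hold on both halves of both intervals;
\item at least one of the sites $0$ and $x$ is $(\ell,E)$-good.
\end{itemize}

Fix such an $\omega$, an energy $E\in I$ and a nilpotent $X\in\fh_E\setminus\{0\}$ with polynomially bounded orbit $(X_n)$. Let $y\in\{0,x\}$ be $(\ell,E)$-good. Let $g_1$ and $g_2$ be the products of the $g_{h_i}(E)$ over $[y-\ell,y)$ and $[y,y+\ell)$ respectively. Up to multiplicative constants,
$$\frac{\|\wedge^k(g_2g_1)\|}{\|\wedge^kg_2\|\,\|\wedge^kg_1\|}\gtrsim e^{-4\epsilon\ell},\qquad\|\wedge^kg_i\|\gtrsim e^{(\Lambda_k-3\epsilon)\ell},$$
and therefore $s_k(g_i)=\|\wedge^kg_i\|/\|\wedge^{k-1}g_i\|\gtrsim e^{(\lambda_k-4\epsilon)\ell}$. We apply Lemma \ref{lemma.compress} to the normalization of $\phi_EX_y$, which is $\ad$-nilpotent. It gives
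$$\max\big(\|X_{y-\ell}\|,\|X_y\|,\|X_{y+\ell}\|\big)\gtrsim e^{(\lambda_k-4(D+1)\epsilon)\ell}\|X_y\|=e^{3\lambda_k\ell/4}\|X_y\|.$$
For large $\ell$, it follows that
\begin{equation}\label{eq.decay}
\|X_y\|\leq e^{-\lambda_k\ell/2}\max\big(\|X_{y-\ell}\|,\|X_{y+\ell}\|\big).
\end{equation}
Since $X_0\neq0$ and the orbit is polynomially bounded, \eqref{eq.decay} fails at $y=0$ for all large $\ell$. So it holds at $y=x$ for all large $|x|$. Using the polynomial bound once more, we get $\|X_x\|\leq e^{-\lambda_k|x|/5}$ for large $|x|$. \qed

\section{Proof of the main statements}

\subsection{Proof of Theorem \ref{thm.main}}

By \S\ref{sec.prelim}, we have to prove Theorem \ref{thm.inter}. Cover $\R\setminus\cE$ by countably many of the neighbourhoods given by Theorem \ref{thm.nil}. Almost every $\omega$ is admissible and satisfies the conclusion of that theorem on each of them.

Fix such an $\omega$. By Propositions \ref{prop.density} and \ref{prop.finite}(1), for $\rho_s$-almost every $E\notin\cE$ the matrix $M(E)J$ is a nilpotent element of $\fh_E$. By \eqref{eq.Ad}, its orbit is $(M_n(E)J)_n$, which is polynomially bounded by Lemma \ref{lemma.shnol}. Hence this orbit decays exponentially. \qed

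\begin{remark}[Quantum walks]\label{rk.walk}
Let $d=p+q$ and write $\psi_n=(a_n,b_n)\in\C^p\oplus\C^q$. Let $C_n$ be i.i.d.\ unitary $d\times d$ matrices whose diagonal blocks $t_n,t_n'$ are invertible, with inverses having a fractional moment. Define a unitary operator $U:(a,b)\mapsto(a',b')$ by $(a'_{n+1},b'_n)=C_n(a_n,b_{n+1})$. Then $U+U^*$ has the form \eqref{eq.H}, with $L_n=\operatorname{diag}(t_n^*,t_n')$.

If $p\neq q$, then $U$ has non-zero index, and its absolutely continuous spectrum is the whole circle whatever the law of $C_n$ \cite{ABJ}. So no amount of disorder takes this model out of the critical case. Theorem \ref{thm.main} shows that $U+U^*$, and hence $U$, almost surely has no singular continuous spectrum.
\end{remark}

\subsection{Proof of Theorem \ref{thm.ac}}

The lower bounds on the multiplicity are given by Proposition \ref{prop.density}(3). For the upper bounds, let $E\notin\cE$, and let $k$ be the integer attached to $\fh_E$ in \S\ref{sec.nil}. Call $\omega$ \emph{regular at $E$} if there is a decomposition $\fh_E=\bigoplus_{t\in\R}\fh^t$ with $\sum_{t>0}\dim\fh^t=k$ and
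$$\lim_{n\to\pm\infty}\tfrac1n\log\|\Ad(\Phi_n(E))Y\|=t\qquad\text{for all }Y\in\fh^t\setminus\{0\}.$$
If $k=0$, the group $\Aut(\fh_E)$ is compact and every $\omega$ is regular at $E$.

\begin{lemma}\label{lemma.rank}
Let $\omega$ be regular at $E\notin\cE$. If $M\geq0$ and $MJ$ is an element of $\fg_E$ with polynomially bounded orbit, then $\rk M\leq r(E)$.
\end{lemma}

\begin{proof}
The space $\fh^t$ consists of the elements whose orbit has norm at most $e^{tn+o(|n|)}$ as $n\to\pm\infty$. Hence $[\fh^t,\fh^{t'}]\subset\fh^{t+t'}$, and the operator equal to $t$ on each $\fh^t$ is a derivation. Derivations of $\fh_E$ are inner, and this one is diagonalizable over $\R$. So it equals $\ad a$, where $a$ belongs to some Cartan subspace $\fa$.

Since $\ad a$ has $k$ positive eigenvalues, no restricted root vanishes on $a$. So $\fh^0$ is the centralizer of $\fa$. The $\fh_E$-component of $MJ$ has a polynomially bounded orbit, so it lies in $\fh^0$. Thus $MJ$ commutes with $\fz_E\oplus\fa$.

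The minimum in \eqref{eq.r} is attained at some $X_0\in\fz_E\oplus\fa$. Indeed, for $Z\in\fz_E$ and $Y\in\fh_E$, the number $\nu(Z+Y)$ does not change when $Y$ is replaced by its hyperbolic Jordan component. This component is conjugate into $\fa$ by an element of the group generated by $\exp\fh_E$, which commutes with $Z$.

By \eqref{eq.Ad}, $e^{tX_0}Me^{tX_0^*}=M$ for all $t\in\R$. So $e^{tX_0}u$ is bounded on $\R$ for every $u$ in the range of $M$. This range is therefore contained in the sum of the eigenspaces of $X_0$ with eigenvalues in $i\R$, whose dimension is at most $\nu(X_0)=r(E)$.
\end{proof}

By Lemma \ref{lemma.shnol}, Proposition \ref{prop.density}(1) and Lemma \ref{lemma.rank}, every admissible $\omega$ satisfies
\begin{equation}\label{eq.upper}
\rk M(E)\leq r(E)\quad\text{for $\rho$-almost every $E\notin\cE$ at which $\omega$ is regular.}
\end{equation}

(1) By Oseledets' theorem and Lemma \ref{lemma.gap}, for each $E\notin\cE$ almost every $\omega$ is regular at $E$. By Fubini's theorem, almost every $\omega$ is regular at Lebesgue-almost every $E$. Then \eqref{eq.upper} gives $\rk W\leq r$ almost everywhere.

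(2) Given $E_0\notin\cE$, let $\omega'$ be the periodic sequence obtained by repeating a word which represents the element $\gamma$ of Lemma \ref{lemma.gap}. If $k=0$, take any periodic sequence. Grouping the generalized eigenspaces of $\Ad\gamma(E)$ by the moduli of the eigenvalues, we see that $\omega'$ is regular at every $E$ near $E_0$. So \eqref{eq.upper} applies to $\omega'$ on a neighbourhood of $E_0$.

(3) By (1), $\sigma_{ac}(H_\omega)$ is almost surely the closure of $\{E\notin\cE:r(E)>0\}$, which is a finite union of intervals. The first inclusion follows from (2). If $E_0\notin\sigma_{ac}(H_\omega)\cup\cE$, then $r=0$ near $E_0$. Since $\tr M=1$, inequality \eqref{eq.upper} shows that the measure $\rho$ of the above sequence $\omega'$ vanishes near $E_0$. Hence $E_0\notin\sigma(H_{\omega'})$. \qed

\subsection{Proof of Theorem \ref{thm.strip}}

If $V_0x=vx$ almost surely, then $H_\omega$ acts on $\ell^2(\Z)\otimes\C x$ as the free Laplacian plus $v$, and both (ii) and (iii) fail. From now on we assume (i). The first step is a commutator computation of the kind introduced in \cite{GM,Go}, carried out over $\K$.

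For $F\in\Mat_d(\K)$, put
$$e^+(F)=\begin{pmatrix}0&F\\0&0\end{pmatrix},\quad e^-(F)=\begin{pmatrix}0&0\\F&0\end{pmatrix},\quad e^0(F)=\begin{pmatrix}F&0\\0&-F\end{pmatrix},$$
and let $\cD=\{F:e^+(F)\in\fg\}$. For $V$ in the support, the transfer matrix is $T_V=\exp(e^+(z-V))J$. Since $T_{V'}T_V^{-1}=\exp e^+(V-V')$ is a unipotent element of $\mathbf G$, all differences $V-V'$ belong to $\cD$. Fix $V$ in the support and put $\widetilde V=z-V$. We have
\begin{gather*}
T_V^{-1}e^+(F)T_V=-e^-(F),\qquad[e^+(F),e^-(F)]=e^0(F^2),\\
[e^0(P),e^+(F)]=e^+(PF+FP),\qquad T_Ve^0(P)T_V^{-1}=e^+(\widetilde VP+P\widetilde V)-e^0(P).
\end{gather*}
In particular, $\cD$ contains all odd polynomials over $\K$ in any of its elements.

\smallskip
\emph{Step 1: if $F\in\cD$ is constant and Hermitian, and $P$ is the orthogonal projection onto its range, then $P$ and $VP+PV$ belong to $\cD$.}

The matrix $\operatorname{sgn}F$ is an odd polynomial in $F$ and has square $P$, so $e^0(P)\in\fg$. Hence $F_1=\widetilde VP+P\widetilde V$ belongs to $\cD$, and so does $PF_1+F_1P-F_1=2P\widetilde VP$. The matrix $P\widetilde VP$ is diagonalizable. It vanishes on $\ker P$, and its eigenvalues on the range of $P$ have the form $z-v_i$ with $v_i\in\R$. These are non-zero in $\K$, and no two of them are opposite. So $P$ is an odd polynomial in $P\widetilde VP$, and $P\in\cD$. Finally $VP+PV=2zP-F_1\in\cD$.

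\smallskip
\emph{Step 2: proof of {\rm(ii)}.}

Let $P\in\cD$ be a constant orthogonal projection of maximal rank. Let $F\in\cD$ be constant and Hermitian, with range projection $P'$. By Step 1, applied to $F$ and then to $P+P'$, the range of $F$ is contained in that of $P$. So $F$ vanishes on $\ker P$.

Taking $F=V-V'$, we see that all matrices in the support agree on $\ker P$. Taking $F=VP+PV$, we see that $V$ preserves $\ker P$. By (i), $\ker P=0$. Thus $1\in\cD$, and the whole support is contained in $\cD$.

The matrices $e^\pm(1)$ and $e^0(1)$ span a copy of $\mathfrak{sl}_2$ in $\fg$, so they lie in $\fh_E$ for every real $E$. As $\nu(e^0(1))=0$, we have $r=0$. Theorems \ref{thm.main} and \ref{thm.ac} now give (ii).

\smallskip
\emph{Step 3: proof of {\rm(iii)}.}

Let $E\notin\cE$. The algebra $\fh_E$ contains $J=e^-(1)-e^+(1)$, and it contains $e^+(V)=\frac12[e^0(1),e^+(V)]$ for every $V$ in the support. Since $J=\exp(\frac\pi2J)$, all the matrices $T_V(E)$ lie in the connected Lie group with Lie algebra $\fh_E$. Moreover $X\mapsto JXJ^{-1}=-X^*$ is a Cartan involution of $\fh_E$. Choose a Cartan subspace $\fa$ which consists of Hermitian matrices and contains $e^0(1)$.

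Let $\chi$ be a weight of $\fa$ in $\C^{2d}$. It is non-zero, because $e^0(1)$ is invertible. The elements of $\fa$ anticommute with $J$, so $J$ maps the weight space of $\chi$ onto that of $-\chi$. Decomposing $J\in\fh_E$ into root components, we conclude that $2\chi$ is a restricted root.

The weights come in opposite pairs. The Cartan decomposition and \eqref{eq.sk} therefore give
$$s_d(\Phi_n(E))\geq s_k(\Ad\Phi_n(E))^{1/2},\qquad s_{d+1}(\Phi_n(E))=s_d(\Phi_n(E))^{-1}.$$
By Lemma \ref{lemma.gap}, applied with $E_0=E$, every Lyapunov exponent of the transfer matrices at $E$ has absolute value at least $\lambda_k/2>0$. \qed

\end{document}
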